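\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\W{{\cal W}}
\def\G{{\cal G}}
\def\Exp{\operatorname{Exp}}
\def\ch{\operatorname{ch}}
\def\gr{\operatorname{gr}}
\def\sgn{\operatorname{sgn}}
\def\Ind{\operatorname{Ind}}
\def\bx{{\bf x}}
\def\by{{\bf y}}

\begin{document}

\baselineskip14pt

\centerline{\Large{Positivity of refined BPS numbers of torus knots}}

\vspace{3ex}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{ABSTRACT}

\bigskip

{\footnotesize
Kameyama and Nawata conjectured that the refined Chern-Simons (CS) amplitudes of a torus knot, summed over all colors, are governed by non-negative integers that refine the LMOV invariants. We prove this for all torus knots and links, all colors, and every framing up to the surface framing, including the zero framing. A standard relation, part of the recursion in the winding numbers of arXiv:1308.3838, turns the framing operator into a second knot operator, so that the generating function becomes an overlap of two extended amplitudes. We realize each extended amplitude by modules on the configuration spaces of points in $\C^2$. Their overlap is a perverse coherent sheaf, and the refined BPS numbers come from the pieces of this sheaf on the diagonal.
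}

\section{Introduction}

Large $N$ duality predicts that the colored HOMFLY polynomials of a knot are determined by integers that count BPS states \cite{OV,LMV}. These are the Labastida-Mari\~no-Ooguri-Vafa (LMOV) invariants. One obtains them by summing the amplitudes over all colors and taking a plethystic logarithm. Their integrality was proved in \cite{LP}, and in arbitrary framing in \cite{LPZ}.

For a torus knot $K_{n,m}$, refined CS theory \cite{AS,Cherednik,GN} deforms the $R$-colored HOMFLY polynomial to an amplitude $Z_R(a,q,t)$. Its generating function defines quantities $F_R$ by
\begin{align}
\sum_R (-\sigma)^{|R|}\, Z_R\, \frac{H_R[Y]}{w_R} \;=\; \Exp\Big[-\frac{1}{M}\sum_{R\neq\varnothing}\sigma^{|R|}\,F_R\; s_R[Y]\Big],\qquad M=(1-q)(1-t).
\label{OV}
\end{align}
Here $H_R$ and $s_R$ are the modified Macdonald and Schur functions, $w_R$ is the Macdonald norm, and $\sigma=\pm1$ is a sign that depends on the framing (see section 2). A priori $F_R$ is only a rational function. Kameyama and Nawata \cite{KN} argued from M-theory that it should be the graded dimension of a space of BPS states. In our variables, and with the overall signs absorbed in (\ref{OV}), their conjecture reads
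\begin{align}
\boxed{\;F_R=\sum_{g,\beta\geq0,\ j\in{\mathbb Z}}\widehat N_{R,g,\beta,j}\;(-M)^g\,(-a)^\beta\,(qt)^j,\quad\mbox{a finite sum with }\widehat N_{R,g,\beta,j}\in{\mathbb Z}_{\geq0}\;}
\label{KN}
\end{align}
\textbf{We prove (\ref{KN}) for every torus knot $K_{n,m}$, every $R$ and every framing $f\leq nm$}, and likewise for torus links. This range contains both the zero framing and the framing $nm$ given by the torus.

Several earlier results lie close to this one. Mellit \cite{Mellit} proved integrality for a large class of plethystic logarithms of Macdonald sums, without control of signs. The knots-quivers correspondence \cite{KRSS}, combined with Efimov's theorem \cite{Efimov}, controls signs for symmetric colors when a quiver is known. Ma \cite{Ma} realized the uncolored amplitude by the Hodge filtration on a cuspidal $D$-module. Boixeda Alvarez, Hameister and Ma \cite{BHM} extended this to all colors, and we use their character formula. It gives positivity \emph{before} the logarithm is taken, in the framing $nm$. To reach (\ref{KN}) one has to lower the framing and then take the logarithm, and both operations introduce signs.

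As in \cite{Sh}, we replace an amplitude by its $\Gamma$-factors, assembled into an extended amplitude $P^{(n,m)}$. We also use a standard relation, one of the two in the recursion of \cite{Sh}, in the form
\begin{align}
\boxed{\;\nabla^k g=P^{(1,k)}_g\;}
\label{trade}
\end{align}
where $\nabla$ is the framing operator. Lowering the framing by $k$ then amounts to pairing $P^{(n,m)}$ with the dual of $P^{(1,k)}$. Both factors are characters of modules that obey one and the same bound on projective dimension. The bound for $(1,k)$ confines the pairing from above, and the bound for $(n,m)$ confines it from below. Together they make it a perverse coherent sheaf, and this forces the logarithm to be positive.

\textbf{Section 2} fixes conventions. \textbf{Section 3} expresses the generating function through modules. \textbf{Section 4} proves a general positivity theorem, deduces (\ref{KN}) and works out the trefoil. The modules are constructed in \textbf{Appendix A}.

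\section{Refined CS theory in the stable limit}

\paragraph{Definition 2.1.} Let $\Lambda$ be the ring of symmetric functions over ${\mathbb Q}(q,t)$, with its usual involution $\omega$. Square brackets denote plethystic substitution, in which $q,t,a$ are monomials, and $\Exp[F]=\exp\sum_j p_j[F]/j$. For a permutation $\tau$, we write $p_\tau$ for the power sum of its cycle type. Our $t$ is inverse to the $t$ of \cite{AS,Sh,KN}. The framing operator is
\begin{align*}
\nabla H_R=T_RH_R,\qquad T_R=\prod_{(i,j)\in R}q^{j-1}t^{i-1}.
\end{align*}
Put $w_R=\prod_{\square\in R}(q^{\rm arm}-t^{{\rm leg}+1})(t^{\rm leg}-q^{{\rm arm}+1})$, and let a bar invert $q$ and $t$. We need two standard identities \cite{GH}:
\begin{align}
\frac1{d!}\sum_{\tau\in S_d}\frac{\sgn\tau}{p_\tau[M]}\;p_\tau\otimes p_\tau=\sum_{|R|=d}\frac{H_R\otimes H_R}{w_R},\qquad\qquad\overline\nabla=\omega\nabla^{-1}\omega .
\label{Cauchy}
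\end{align}

\paragraph{Definition 2.2. Knot operators.} For coprime $n\geq1$, $m\geq0$ and $g\in\Lambda$, the knot operator $\W^{(n,m)}_g$ on $\Lambda$ is obtained from multiplication by $g$ through the $SL(2,{\mathbb Z})$ symmetry of the elliptic Hall algebra. We normalize it as the operator $g[-MX^{m,n}]$ of \cite[\S3]{BHMPS}. By \cite{GN}, these operators are the stable limits of the knot operators of refined CS theory. The map $g\mapsto\W^{(n,m)}_g$ is an algebra homomorphism. Following \cite{Sh}, we call
\begin{align*}
P^{(n,m)}_g=\W^{(n,m)}_g\cdot1
\end{align*}
the \textbf{extended amplitude}. It has degree $n\deg g$, and its Macdonald coefficients are the $\Gamma$-factors. The coefficients of $P^{(n,m)}_{p_\tau}$ are Laurent polynomials, symmetric in $q$ and $t$.

We use three known properties.

\paragraph{Property I. Recursion.} $\W^{(1,0)}_g$ is multiplication by $g$, and $\nabla\,\W^{(n,m)}_g=\W^{(n,n+m)}_g\,\nabla$ \cite{Sh,BHMPS}. Applying this $k$ times gives (\ref{trade}).

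\paragraph{Property II. Classical limit.} On symmetric functions over ${\mathbb Q}[q^{\pm1},t^{\pm1}]$, the operator $\W^{(n,m)}_{p_1}$ is congruent modulo $M$ to a multiplication operator. Indeed, by \cite{Negut} it is a combination, with Laurent polynomial coefficients, of products of modes of the operator $F\mapsto\Exp[-zX]\,F[X+M/z]$.

\paragraph{Property III. Unrefined limit.} At $t=1/q$ one has the Rosso-Jones formula, in the form given in \cite{BGLX}:
\begin{align}
\omega P^{(n,m)}_{p_j}=(-1)^{j-1}\,q^{-\frac{(jm-1)(jn-1)+j-1}{2}}\;\frac{1-q^j}{1-q^{jm}}\;h_{jn}\Big[X\,\frac{1-q^{jm}}{1-q}\Big].
\label{RJ}
\end{align}

\paragraph{Definition 2.3. Amplitudes.} Let $n,m\geq1$ be coprime. Take the torus link made of $L$ parallel copies of $K_{n,m}$, with colors $\vec R=(R_1,\ldots,R_L)$ and framing $f$ on each component. Put
\begin{align*}
k=nm-f,\qquad\sigma=(-1)^{m+k},\qquad H_{\vec R}=H_{R_1}\cdots H_{R_L}.
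\end{align*}
The refined CS amplitude is
\begin{align}
Z_{\vec R}=\big(T_{R_1}\cdots T_{R_L}\big)^{-k}\;P^{(n,m)}_{H_{\vec R}}[1-a].
\end{align}
For the unknot in zero framing, $Z_R=H_R[1-a]$.

To compare with \cite{KN}, note that the left side of (\ref{OV}) is the functional $H_R[X]\mapsto\sigma^{|R|}Z_R$ applied to $\Exp[-XY/M]$. The substitutions $Y=(t-1)x$ and $Y=t(q-1)x$ turn this kernel into the two Cauchy kernels for ordinary Macdonald polynomials in $X/(1-t^{-1})$. They give the two brane partition functions of \cite{KN}. The genus variable there is $M/\sqrt{qt}$, and spin is counted by powers of $-\sqrt{qt}$; the product of the two is our $-M$. Rescaling $Z_R$ by the $|R|$-th power of a monomial only rescales $F_R$.

\section{Extended amplitudes as modules}

Let $V=\C^2$, with coordinate functions $x,y$ of weights $q,t$. Let ${\mathbb A}=\big((\C^*)^2\ltimes V\big)\times{\mathbb H}$, where ${\mathbb H}$ is a product of general linear groups acting trivially on $V$. For a finite set $I$, the group ${\mathbb A}$ acts diagonally on $V^I$. All sheaves on $V^I$ below are ${\mathbb A}$-equivariant, and a complex is an object of the bounded derived category of such coherent sheaves. For a set partition $\pi$ of $I$, let $U_\pi\subset V^I$ be the open set where points from different blocks are distinct.

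\paragraph{Definition 3.1.} A \textbf{factorizable system} consists of complexes $K_I$ on $V^I$, for all non-empty finite $I$ and functorial in bijections, together with isomorphisms
\begin{align*}
K_I\big|_{U_\pi}\simeq\big(\boxtimes_{b\in\pi}K_b\big)\big|_{U_\pi}
\end{align*}
compatible with bijections and with refinement of partitions. We write $K_d$ for $K_{\{1,\ldots,d\}}$. The system is \textbf{admissible} if each $K_I$ is a module over $\C[V^I]$, placed in degree $0$, of projective dimension at most $|I|-1$.

\paragraph{Definition 3.2.} Let $\ch K_d$ be the alternating sum of the characters of $H^i(V^d,K_d)$ under $S_d\times(\C^*)^2\times{\mathbb H}$. We record $S_d$ by the Frobenius characteristic in an alphabet $\Theta$ and write
\begin{align}
\ch K_d=\frac1{d!}\sum_{\tau\in S_d}\kappa(\tau)\,\frac{p_\tau[\Theta]}{p_\tau[M]} .
\label{kappa}
\end{align}
For a module, $\kappa(\tau)$ is the alternating trace on the generators of an equivariant free resolution.

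\paragraph{Theorem 3.1. Modules.} Let $n\geq1$, $m\geq0$ be coprime, and let ${\sf X}$ be a vector space with $GL({\sf X})$-character $X$. There is an admissible system $N^{(n,m)}({\sf X})$ with
\begin{align}
\kappa(\tau)=(\sgn\tau)^{n+m}\,\big(\omega P^{(n,m)}_{p_\tau}\big)[X].
\label{character}
\end{align}

\paragraph{} For $(n,m)=(1,0)$ one takes $N_I={\sf X}^{\otimes I}\otimes\C[V^I]$. The other cases are proved in \textbf{Appendix A}.

Now fix the data of Definition 2.3 with $k\geq0$. Take vector spaces ${\sf X},{\sf Y}_1,\ldots,{\sf Y}_L$ of arbitrarily large dimension, with characters $X,Y_1,\ldots,Y_L$. Set
\begin{align}
N_I=N^{(n,m)}_I({\sf X}),\qquad N'_I=\bigoplus_{I=I_1\sqcup\ldots\sqcup I_L}\boxtimes_{i}\;N^{(1,k)}_{I_i}({\sf Y}_i^*),\qquad K_I=R{\cal H}om(N'_I,N_I),
\label{overlap}
\end{align}
where an empty $I_i$ contributes $\C$. The system $N'$ is admissible, because projective dimensions add under $\boxtimes$. The system $K$ is factorizable, because $R{\cal H}om$ commutes with $\boxtimes$ and with restriction to open sets.

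\paragraph{Theorem 3.2. Framing as an overlap.} Let $\varepsilon=n+m+k+1$. The character of the $\sgn^\varepsilon$-isotypic part of $K_d$ is
\begin{align}
\sum_{|\vec R|=d}\big(\omega P^{(n,m)}_{H_{\vec R}}\big)[X]\;\prod_{i=1}^L\frac{T_{R_i}^{-k}\,H_{R_i}[Y_i]}{w_{R_i}} .
\label{overlapchar}
\end{align}
This expression is symmetric in $q$ and $t$.

\paragraph{Proof.} By (\ref{character}) and the recursion (\ref{trade}), the system $N^{(1,k)}({\sf Y}^*)$ has $\kappa(\tau)=(\sgn\tau)^{k+1}\omega\nabla^kp_\tau$, evaluated on ${\sf Y}^*$. Dualizing a free resolution inverts $q,t$ and replaces ${\sf Y}^*$ by ${\sf Y}$. By the second identity in (\ref{Cauchy}), the result is $(\sgn\tau)^k(\nabla^{-k}p_\tau)[Y]$.

The summands of $N'_d$ with $|I_i|=d_i$ form a module induced from $S_{d_1}\times\ldots\times S_{d_L}$. By Frobenius reciprocity, they contribute
\begin{align}
\sum_{\tau_1,\ldots,\tau_L}\big(\omega P^{(n,m)}_{p_{\tau_1}\cdots p_{\tau_L}}\big)[X]\;\prod_i\frac{(\sgn\tau_i)^{\varepsilon+n+m+k}}{d_i!\;p_{\tau_i}[M]}\,\big(\nabla^{-k}p_{\tau_i}\big)[Y_i]
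\label{powersums}
\end{align}
to the isotypic part. The exponent $\varepsilon+n+m+k$ is odd. Applying the first identity in (\ref{Cauchy}) for each $i$ gives (\ref{overlapchar}). Every term of (\ref{powersums}) is symmetric in $q,t$. \hfill$\square$

\section{Positivity}

It is known that the characters of a factorizable system sum to a plethystic exponential \cite[\S5.3]{Okounkov}. We show that perversity determines the signs in the exponent.

\paragraph{Definition 4.1.} A complex $K$ on an invariant open subset of $V^I$ is \textbf{perverse} if, at the generic point $z$ of every invariant irreducible closed subset,
\begin{align*}
{\cal H}^i(K)_z=0\ \mbox{ for }i>\lfloor r/2\rfloor,\qquad H^i_z(K)=0\ \mbox{ for }i<\lfloor r/2\rfloor,\qquad r=\operatorname{codim}z .
\end{align*}
Here $H^i_z$ is local cohomology. The function $\lfloor r/2\rfloor$ is a monotone and comonotone perversity. Hence, by the theorem of Deligne and Arinkin-Bezrukavnikov \cite{AB}, perverse complexes form the heart of a $t$-structure. Restriction to invariant open sets is exact. Objects and morphisms of the heart glue along invariant open covers, since there are no negative Ext's \cite[\S3.2]{BBD}.

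\paragraph{Theorem 4.1. Overlaps are perverse.} If $N$ and $N'$ are admissible, then $R{\cal H}om(N'_I,N_I)$ is perverse.

\paragraph{Proof.} Let $z$ have codimension $r$. Let $\pi$ record which of the points coincide at $z$, and put $c=|I|-|\pi|$. Then $z\in U_\pi$ and $r\geq2c$. By factorization, both modules have projective dimension at most $c$ at $z$.

The bound for $N'$ shows that the stalk lies in degrees $\leq c\leq\lfloor r/2\rfloor$. The bound for $N$ and the Auslander-Buchsbaum formula give $\operatorname{depth}N_z\geq r-c$. Therefore
\begin{align*}
R\Gamma_z\,R{\rm Hom}(N'_z,N_z)=R{\rm Hom}(N'_z,R\Gamma_zN_z)
\end{align*}
lies in degrees $\geq r-c\geq r/2$. \hfill$\square$

\paragraph{Theorem 4.2. Positivity of the logarithm.} Let $K$ be a factorizable system of perverse complexes. There are finite-dimensional representations $B_d$ of $S_d\times(\C^*)^2\times{\mathbb H}$ such that
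\begin{align}
1+\sum_{d\geq1}\ch K_d=\Exp\Big[\frac1M\sum_{d\geq1}(-1)^{d-1}\ch B_d\Big].
\label{log}
\end{align}

\paragraph{Proof.} We begin with two observations.

First, let ${\cal F}$ be a Cohen-Macaulay sheaf of codimension $2c'$. At a point of its support of codimension $r$, the local cohomology of ${\cal F}[-c']$ sits in degree $r-c'$. Hence ${\cal F}[-c']$ is perverse. Call such complexes \emph{elementary}. External products of elementary complexes are elementary.

Second, the small diagonal $\Delta\subset V^I$ is a single ${\mathbb A}$-orbit, of codimension $2c$ with $c=|I|-1$. So every coherent sheaf supported on $\Delta$ is Cohen-Macaulay. Moreover, a complex that is perverse off $\Delta$ is perverse if and only if
\begin{align}
\mbox{its stalks along }\Delta\mbox{ lie in degrees }\leq c,\quad\mbox{ and its }R\Gamma_\Delta\mbox{ lies in degrees }\geq c .
\label{test}
\end{align}

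By induction on $|I|$ we construct a finite increasing filtration of $K_I$ by perverse subobjects, indexed by ${\mathbb Q}$, a ${\mathbb Q}$-graded coherent sheaf ${\cal B}_I$ supported on $\Delta$, and a graded isomorphism
\begin{align}
\gr K_I\;\simeq\;\bigoplus_\pi\;\boxtimes_{b\in\pi}\,\big({\cal B}_b\big[1-|b|\big]\big).
\label{gr}
\end{align}
These data are to be compatible with bijections and with factorization, where an external product carries the product filtration. The product filtration makes sense for the following reason. External products of subquotients of the filtrations are iterated extensions of elementary complexes, hence perverse. So $\boxtimes$ is exact on these subquotients, and $\gr$ of a product is the product of the $\gr$'s.

For $|I|=1$ the complex $K_I$ is a vector bundle. We put ${\cal B}_I=K_I$, with index $0$.

\medskip\noindent\emph{Off the diagonal.} Let $|I|\geq2$. The sets $U_\pi$ with $|\pi|\geq2$ cover $V^I\setminus\Delta$. The intersection of two of them is the set attached to the common refinement. By induction, the product filtrations on the $U_\pi$ agree on intersections, so they glue. The isomorphisms (\ref{gr}) glue as well. We obtain a filtration of $K_I$ off $\Delta$, with jumps $s_1>\ldots>s_l$. Its graded piece of index $s_j$ is the restriction of $E_j$, the part of that index in the sum of the terms of (\ref{gr}) with $|\pi|\geq2$.

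Each $E_j$ is defined on all of $V^I$, and is a sum of elementary complexes with $c'<c$. Thus $E_j$ lies in degrees $\leq c-1$, and $R\Gamma_\Delta E_j$ lies in degrees $\geq c+1$. Let $\iota$ be the inclusion of $V^I\setminus\Delta$. The triangle $R\Gamma_\Delta E_j\to E_j\to R\iota_*\iota^*E_j$ gives
\begin{align}
{\rm Hom}(C,E_j)={\rm Hom}(\iota^*C,\iota^*E_j)\qquad\mbox{for every $C$ in degrees }\leq c-1 .
\label{extend}
\end{align}

\medskip\noindent\emph{Across the diagonal.} Put $C_1=K_I$. Suppose that $C_j\subset K_I$ is a perverse subobject that restricts to the filtration step of index $s_j$. Off $\Delta$ it lies in degrees $\leq c-1$, so ${\cal H}^c(C_j)$ is supported on $\Delta$. Let $C_j'$ be the ordinary truncation of $C_j$ to degrees $\leq c-1$. By (\ref{extend}), the projection $\iota^*C'_j\to\iota^*E_j$ extends uniquely to a map $C'_j\to E_j$. Define $C_{j+1}$ by the second of the triangles
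\begin{align*}
C'_j\to C_j\to{\cal H}^c(C_j)[-c],\qquad\qquad C_{j+1}\to C'_j\to E_j .
\end{align*}
The long exact sequences show that $C'_j$ and $C_{j+1}$ satisfy (\ref{test}). Off $\Delta$ they are consecutive steps of the filtration. So they are perverse, and both triangles are short exact sequences of perverse complexes.

The last object $C_{l+1}$ is supported on $\Delta$, so by (\ref{test}) it is a sheaf in degree $c$. The chain $C_1\supset C'_1\supset C_2\supset\ldots\supset C_{l+1}\supset0$ therefore has as its quotients the $E_j$, alternating with sheaves on $\Delta$ placed in degree $c$. Give these sheaves indices that interlace the $s_j$ and depend only on $|I|$, and let ${\cal B}_I$ be their sum. This gives (\ref{gr}). Compatibility with factorization holds by construction. Compatibility with bijections holds because each subobject and each map was uniquely determined.

\medskip\noindent\emph{Characters.} The sum over set partitions in (\ref{gr}), with the Koszul sign rule for the shifts, gives
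\begin{align*}
1+\sum_d\ch K_d=\Exp\Big[\sum_d(-1)^{d-1}\ch{\cal B}_d\Big].
\end{align*}
By translation equivariance, $\Gamma({\cal B}_d)=B_d\otimes\C[V]$, where $V$ records the center of mass and $B_d$ is the restriction to center of mass zero. This restriction is supported at one point, so it is finite-dimensional. Hence $\ch{\cal B}_d=\ch B_d/M$. \hfill$\square$

\paragraph{Theorem 4.3. Refined BPS numbers.} Let $n,m\geq1$ be coprime, $L\geq1$ and $f\leq nm$. Define $F_{\vec R}$ by
\begin{align}
\sum_{\vec R}(-\sigma)^{|\vec R|}\,Z_{\vec R}\,\prod_i\frac{H_{R_i}[Y_i]}{w_{R_i}}=\Exp\Big[-\frac1M\sum_{|\vec R|>0}\sigma^{|\vec R|}\,F_{\vec R}\,\prod_is_{R_i}[Y_i]\Big].
\label{main}
\end{align}
Then $F_{\vec R}$ is symmetric in $q,t$, and
\begin{align*}
F_{\vec R}\in\N\big[q^{\pm1},t^{\pm1},-a\big]\qquad\mbox{and}\qquad F_{\vec R}\in\N\big[(qt)^{\pm1},-M,-a\big].
\end{align*}
For $L=1$, the second inclusion is the conjecture (\ref{KN}).

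\paragraph{Proof.} By Theorem 4.1, we may apply Theorem 4.2 to the system (\ref{overlap}). In (\ref{log}) substitute $p_j[\Theta]=(-1)^\varepsilon$ for all $j$. This substitution commutes with $\Exp$. In degree $d$ it extracts the $\sgn^\varepsilon$-isotypic part and multiplies it by $(-1)^{\varepsilon d}$. By Theorem 3.2,
\begin{align}
\sum_{\vec R}(-1)^{\varepsilon|\vec R|}\big(\omega P^{(n,m)}_{H_{\vec R}}\big)[X]\prod_i\frac{T_{R_i}^{-k}H_{R_i}[Y_i]}{w_{R_i}}=\Exp\Big[-\frac1M\sum_{d\geq1}(-1)^{(\varepsilon+1)d}\,b_d\Big].
\label{extendedmain}
\end{align}
Here $b_d$ is the character of the $\sgn^\varepsilon$-isotypic part of $B_d$. The left side shows that $b_d$ is a polynomial of degree $nd$ in $X$ and of total degree $d$ in the $Y_i$. Being a character, it is a combination of products $s_Q[X]\prod_is_{R_i}[Y_i]$ with coefficients in $\N[q^{\pm1},t^{\pm1}]$. Since the dimensions of ${\sf X}$ and ${\sf Y}_i$ are arbitrary, this holds for symmetric functions.

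Now put $X=a-1$. For $g$ of degree $nd$ we have $(\omega g)[a-1]=(-1)^{nd}g[1-a]$. Also, $s_Q[1-a]$ equals $(1-a)(-a)^j$ if $Q$ is a hook with $j+1$ rows, and vanishes otherwise. Since $(-1)^{\varepsilon+n}=-\sigma$, eq. (\ref{extendedmain}) becomes (\ref{main}), and the first inclusion follows. The symmetry comes from Theorem 3.2.

For the second inclusion, it remains to show that $q^r+t^r\in\N[qt,-M]$ for $r\geq1$. We have
\begin{align*}
q^r+t^r=1+(qt)^r+(-M)\sum_{0\leq i,j<r}q^it^j .
\end{align*}
The last sum is a sum of terms $(qt)^i$ and $(qt)^i(q^{r'}+t^{r'})$ with $0<r'<r$, so the claim follows by induction on $r$. \hfill$\square$

\paragraph{Example: the trefoil in zero framing.} Here $(n,m)=(2,3)$, $k=6$ and $\sigma=-1$. The known amplitudes \cite{AS,Cherednik} are, in our normalization,
\begin{align*}
Z_{[1]}&=(1-a)\big(1-a(q+t)\big),\\
Z_{[2]}&=q^{-3}(1-a)(1-aq)\Big((1-at)(1-aqt)-aq^2(1+q)(1-at)+a^2q^5\Big),
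\end{align*}
and $Z_{[11]}$ is $Z_{[2]}$ with $q$ and $t$ exchanged. Eq. (\ref{OV}) gives $F_{[1]}=Z_{[1]}$ and
\begin{align*}
F_{[11]}&=(qt)^{-2}(1-a)(1-aq)(1-at)(1-aqt)(q+t),\\
F_{[2]}&=(qt)^{-3}(1-a)(1-aq)(1-at)\Big(q^2+qt+t^2+q^2t^2-a\,qt\,(q+t)^2\Big).
\end{align*}
Both lie in $\N[q^{\pm1},t^{\pm1},-a]$. The numbers $\widehat N$ are read off by substituting $q+t=1+qt-M$.

\section{Conclusion and discussion}

We have proved that the refined BPS numbers of torus knots and links are non-negative integers, finitely many of them non-zero for each color, in all framings $f\leq nm$.

\paragraph{Signs of the LMOV invariants.} At $qt=1$ one has $-M=(q^{1/2}-q^{-1/2})^2$, the genus variable of \cite{LMV}. The ordinary LMOV invariants of a torus knot are therefore $\pm\sum_j\widehat N_{R,g,\beta,j}$, with no cancellation in the sum. For a given knot and framing, the sign depends only on $|R|$ and on the parity of $\beta$.

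\paragraph{Extended amplitudes.} Eq. (\ref{extendedmain}) is stronger than the conjecture. It gives Schur positivity in $X$ as well, before the specialization $X=a-1$, which sees only hooks. The same proof applies when $(1,k)$ is replaced by any coprime pair of positive integers.

\paragraph{Larger framings.} The case $f>nm$ is not covered. There the natural replacement for $R{\cal H}om$ is a derived tensor product, and the depth estimate in Theorem 4.1 no longer applies.

\section*{Appendix A: Proof of Theorem 3.1}

Let $m\geq1$. The construction follows Ginzburg \cite{Ginzburg}, who treated $m=1$, and \cite{Ma,BHM}. We keep the eigenvalues as extra coordinates, so as to obtain modules over $\C[V^I]$.

Put ${\sf E}_I=\C^m\otimes\C^I$, $G=GL({\sf E}_I)$ and ${\mathfrak g}={\rm Lie}\,G$. Identify $T^*{\mathfrak g}$ with pairs of matrices $(\bx,\by)$. On the regular nilpotent orbit of $\mathfrak{sl}_m$, take the equivariant rank one local system on which a central element $\zeta\in SL_m$ acts by $\zeta^n$. Let ${\cal C}$ be its minimal extension, as a $D$-module. It is cuspidal because $\gcd(n,m)=1$. Letting scalars act with weight $n$ makes ${\cal C}$ a $GL_m$-equivariant $D$-module with twist $\frac nm{\rm tr}$.

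Let ${\cal M}_1$ be the direct image of ${\cal C}\boxtimes{\cal O}_\C$ under $(\bx_0,x)\mapsto(\bx_0+x,x)\in\mathfrak{gl}_m\times\C$. For an ordered set $I$, let ${\cal M}_I$ on ${\mathfrak g}\times\C^I$ be the parabolic induction of ${\cal M}_1^{\boxtimes I}$. That is, we pull back to the block triangular algebra ${\mathfrak p}$, spread over $G\times_P{\mathfrak p}$, and push forward to ${\mathfrak g}$, carrying the coordinates $x_a$ along. The induction is formed for $SL({\sf E}_I)$, on which the twist vanishes, and scalars act with weight $n|I|$. Let ${\cal S}_I$ be the direct image of ${\cal M}_I$ on ${\mathfrak g}$. This last projection is finite on the support. We use the following results.

\begin{enumerate}
\item[(a)] \cite{Lusztig,Mirkovic} The characteristic variety of ${\cal C}$ consists of pairs of commuting nilpotent matrices. The complex ${\cal S}_I$ is a single $D$-module. It is the minimal extension from the part of its support where the $x_a$ are distinct, and it carries the Springer action of the symmetric group.

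\item[(b)] \cite{Saito,Laumon} All these modules underlie pure Hodge modules, with complex coefficients. If $\rho:Z\to Z'$ is projective on the support of such a module ${\cal M}$, the filtered direct image is strict. Up to a shift of grading,
\begin{align*}
\gr\rho_+{\cal M}=R\rho_*\big(\omega_{Z/Z'}\otimes\gr{\cal M}\otimes^L_{{\rm Sym}\,T_Z}\rho^*{\rm Sym}\,T_{Z'}\big).
\end{align*}

\item[(c)] \cite[\S1.3]{BHM} Grade $\gr{\cal S}_d$ by dilation and by Hodge degree, so that the entries of $\bx$ and $\by$ have weights $q$ and $t$. Then
\begin{align*}
\ch\big(\gr{\cal S}_d\otimes{\rm Sym}({\sf E}_d^*\otimes{\sf X})\big)^G=\sum_{|Q|=d}\big(\omega P^{(n,m)}_{s_Q}\big)[X]\;s_Q\Big[\frac\Theta{1-q}\Big].
\end{align*}
\end{enumerate}
In \cite{BHM}, (c) is stated for $\mathfrak{sl}$, which contributes a factor $1-q$, and in the Schur-Weyl dual form. We use (c) only up to a shift of the bigrading and a twist by the sign character of $S_d$. Both are fixed independently in Step 5.

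Put $\G_I=\gr{\cal M}_I$, a bigraded $G$-equivariant module on $T^*{\mathfrak g}\times T^*\C^I$, and define
\begin{align*}
N_I=\big(\G_I\otimes{\rm Sym}({\sf E}_I^*\otimes{\sf X})\big)^G .
\end{align*}
The Hodge filtration is $G$-stable, so the entries of $[\bx,\by]$ annihilate $\G_I$. We identify $T^*\C^I$ with $V^I$, scaling $y$ so that $\G_1=\gr{\cal C}\otimes\C[x,y]$ is supported where $\bx-x$ and $\by-y$ are nilpotent. This uses (a).

Where the $x_a$ are distinct, $G\times_P{\mathfrak p}$ coincides near the support with $G\times_{P_0}{\mathfrak p}_0$, where $P_0$ is the Levi subgroup. This space does not involve the order of $I$. By (a) and the finiteness of the projection, ${\cal M}_I$ is the minimal extension from this locus. So ${\cal M}_I$, with its Hodge filtration, is independent of the order and functorial in bijections. The resulting action on ${\cal S}_d$ is the Springer action, up to sign.

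\paragraph{Step 1. A Koszul formula.} Let $I=I'\sqcup I''$. From now on $P$ is the corresponding two-block parabolic, with ${\mathfrak p}={\mathfrak p}_0\oplus{\mathfrak u}$. By transitivity, ${\cal M}_I$ is induced from ${\cal M}_{I'}\boxtimes{\cal M}_{I''}$. We claim that
\begin{align}
\G_I\simeq R\Ind_P^G\Big(\big(\G_{I'}\boxtimes\G_{I''}\big)\otimes_{\C[{\mathfrak p}_0^2]}\C[{\mathfrak p}^2]\otimes\Lambda^\bullet{\mathfrak u}^*\Big),
\label{Koszul}
\end{align}
with the Koszul differential of $[\bx,\by]\in{\mathfrak u}$.

Apply (b) to $Z=G\times_P{\mathfrak p}\to{\mathfrak g}$. A covector to $Z$ at $(1,\bx)$ is a pair $(\xi,\eta)\in{\mathfrak g}^*\times{\mathfrak p}^*$ with $\xi|_{\mathfrak p}=[\bx,\eta]$. The codifferential sends $\by$ to $([\bx,\by],\by|_{\mathfrak p})$. The associated graded module on $T^*Z$ is $\G_{I'}\boxtimes\G_{I''}$, placed on the locus $\eta|_{\mathfrak u}=0$, $\xi=0$. The first equation pulls back transversally to $\by\in{\mathfrak p}$. After that $\xi\in{\mathfrak p}$, and its Levi component already acts by zero. Its ${\mathfrak u}$-component produces the Koszul complex. Finally, $\omega_Z$ is trivialized by a $G$-invariant volume form. This proves (\ref{Koszul}).

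Two facts follow from (\ref{Koszul}) by induction. First, the simultaneous translations of $(\bx,\by)$ and of all points $(x_a,y_a)$ act on $\G_I$. Second, on the support of $\G_I$ the joint spectrum of $(\bx,\by)$ consists of the points $(x_a,y_a)$, each taken $m$ times.

Only ${\rm Sym}^{n|I|}$ contributes to $N_I$, so $N_I$ is finitely generated over $\C[{\mathfrak g}^2]^G\otimes\C[V^I]$. By the second fact, each invariant in $\C[{\mathfrak g}^2]^G$ acts as an element of $\C[V^I]$ plus a nilpotent operator. Hence $N_I$ is finitely generated over $\C[V^I]$.

\paragraph{Step 2. Factorization.} Let $(\bx_0,\by_0)$ be the Levi component of $(\bx,\by)$. The commuting operators ${\rm ad}\,\bx_0$ and ${\rm ad}\,\by_0$ on ${\mathfrak u}$ have joint eigenvalues $(x_a-x_b,\,y_a-y_b)$, with $a\in I'$ and $b\in I''$. Over $U_{\{I',I''\}}$ these are non-zero, so the Koszul complex ${\mathfrak u}\to{\mathfrak u}^2\to{\mathfrak u}$ of the two operators is exact.

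The second map is the equation $[\bx,\by]=0$ on the ${\mathfrak u}$-components. The first map describes conjugation by $\exp{\mathfrak u}$. So the equations in (\ref{Koszul}) form a regular sequence, and their solutions form the free $\exp{\mathfrak u}$-orbit of $(\bx_0,\by_0)$. The complex in brackets is therefore a resolution of $\Ind_{P_0}^P(\G_{I'}\boxtimes\G_{I''})$. Since $G/P_0$ is affine, we get $\G_I\simeq\Ind_{P_0}^G(\G_{I'}\boxtimes\G_{I''})$ over this open set. Frobenius reciprocity gives
\begin{align*}
\varphi_{I',I''}:\ N_I\simeq N_{I'}\boxtimes N_{I''}\qquad\mbox{over }U_{\{I',I''\}} .
\end{align*}

\paragraph{Step 3. Projective dimension.} Apply (b) to the projection ${\mathfrak g}\times\C^d\to{\mathfrak g}$. It gives
\begin{align}
\G_d\otimes^L_{\C[y_1,\ldots,y_d]}\C\simeq\gr{\cal S}_d ,
\label{mody}
\end{align}
equivariantly for $S_d$ up to the sign character. The right side lies in degree $0$ by (a). Hence $y_1,\ldots,y_d$ is a regular sequence on the graded module $N_d$. The quotient is equivariant under translation in $x$, so $x_1+\ldots+x_d$ is not a zero divisor on it. Thus $N_d$ has depth at least $d+1$ at the origin. Being graded, it has projective dimension at most $d-1$.

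Together with Step 2, this gives $\operatorname{depth}(N_I)_z\geq\frac12\operatorname{codim}z$ at every point $z$, as in the proof of Theorem 4.1. In particular, $N_I$ is torsion-free.

\paragraph{Step 4. Compatibilities.} Since the modules are torsion-free, it is enough to compare the maps $\varphi$ where all $x_a$ are distinct. There $Z=G\times_{P_0}{\mathfrak p}_0$ is \'etale over ${\mathfrak g}$ near the support. This gives tautological isomorphisms $N_I\simeq N_{I'}\boxtimes N_{I''}$ that do not involve $P$. They are symmetric and associative.

The map $\varphi_{I',I''}$ differs from the tautological one only through the trivialization of $\omega_{Z/{\mathfrak g}}$, that is, by the Jacobian of $Z\to{\mathfrak g}$. This Jacobian is the resultant of the characteristic polynomials of the two blocks of $\bx_0$. The resultant is homogeneous and bimultiplicative, and it changes by $(-1)^{m|I'||I''|}$ when the blocks are exchanged.

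We therefore tensor $N_I$ with $(\det\C^I)^{\otimes m}$, and shift its bigrading so that the maps $\varphi$ preserve degrees. They are then symmetric and associative. They intertwine the translations by construction. So $N$ is an admissible system.

\paragraph{Step 5. The character.} Write $P_g=P_g^{(n,m)}$. Dividing by $y_1,\ldots,y_d$ replaces $\Theta$ by $(1-t)\Theta$ in (\ref{kappa}). So (\ref{mody}) and (c) give
\begin{align*}
\kappa(\tau)=q^{\alpha_d}\,t^{\beta_d}\,(\sgn\tau)^{e_d}\;\omega P_{p_\tau},\qquad\tau\in S_d,
\end{align*}
for some $\alpha_d,\beta_d,e_d$. Normalize the bigrading of $\gr{\cal C}$ so that $\alpha_1=\beta_1=0$. By (\ref{RJ}), $P_{p_1}$ and $P_{p_2}$ do not vanish at $q=t=1$.

The modules $N_d$ and $N_1^{\boxtimes d}$ agree outside codimension two. Hence their values of $\kappa(1)$ agree modulo $(1-q,1-t)^2$. By Property II, $P_{p_1^d}\equiv(P_{p_1})^d$ modulo $M$. So $q^{\alpha_d}t^{\beta_d}\equiv1$ modulo $(1-q,1-t)^2$, which forces $\alpha_d=\beta_d=0$.

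To find $e_d$, note that $\kappa(\tau)$, at given values of $q,t$, is the trace of $(\tau,q,t)$ on the derived fiber at any point fixed by this element. First take $\tau=(12)$, $q=t=1$, and a point where only the first two coordinates coincide. By factorization, the trace is the one for $d=2$ multiplied by $(\omega P_{p_1})^{d-2}$. By Property II, $P_{p_2p_1^{d-2}}\equiv P_{p_2}(P_{p_1})^{d-2}$ modulo $M$. Hence $e_d\equiv e_2$ modulo $2$ for all $d\geq2$.

Finally take $d=2$, $\tau=(12)$, $q=t=-1$, and the fixed point $(v,-v)$ with $v\neq0$. Near this point $N_2=N_1\boxtimes N_1$ is free, and $\tau$ exchanges the factors. So the trace is $\omega P_{p_1}$ with all variables squared. By (\ref{RJ}) with $j=1$, this is $\frac1m h_n\big[m\,p_2[X]\big]$. On the other hand, (\ref{RJ}) with $j=2$ and $q\to-1$ gives
\begin{align*}
\omega P_{p_2}=(-1)^{n+m}\,\frac1m\,h_n\big[m\,p_2[X]\big].
\end{align*}
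Therefore $e_2\equiv n+m$ modulo $2$, which proves (\ref{character}). \hfill$\square$

\end{document}
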